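\documentclass{IEEEtran}
\onecolumn
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{lemma}{Lemma}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\GT}{G^{\mathsf{T}}}
\begin{document}

\title{Index Coding Is Not Reversible}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the optimal rate of an index coding problem changes when every edge of its side information graph is reversed. The best linear rate does not change. Whether the optimal rate can change has been an open question, also posed in terms of guessing games. We give explicit instances with $N$ decoders that have a zero-error scalar code of length $N^{1/8+o(1)}$, while after reversal every code, of any block length, requires rate at least $N^{1/4}/2$. The converse follows from a new lower bound that runs over a two-dimensional array of decoders. The code has two layers, which operate in different characteristics. Using more layers, we also obtain undirected instances with optimal rate $N^{o(1)}$ for which every linear code, over any field, ring, or abelian group, requires rate $N^{1-o(1)}$. The exponent of this second gap is the largest possible.
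\end{abstract}

\section{Introduction}

In \emph{index coding}~\cite{birk,baryossef}, an encoder holds $N$ independent binary sources and sends one message to $N$ decoders. Each decoder wants one of the sources and already has some of the others. An instance is described by a directed graph $G$, with an edge from $v$ to $w$ if Decoder $v$ has source $w$. The goal is to estimate the optimal rate $R_{opt}(G)$ of the message when the encoder may use an arbitrary code of arbitrary block length.

Unal and Wagner~\cite{unal} treat this as a rate-distortion problem with side information, and ask for estimates that are guaranteed to be near the optimal rate. They derive a lower bound, called DSM+, by ordering the decoders and giving each one the knowledge of its predecessors. They pair it with schemes built from mod-2 sums and binning, and show that the bounds meet in several cases. We examine two features that these bounds share with many others. The lower bound is blind to a reversal of all the edges of $G$, and the schemes can be realized by linear codes. We show that each feature, on its own, forces a polynomial loss.

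Let $\GT$ denote $G$ with its edges reversed. The DSM+ bound, which for a graph is the size of a largest acyclic induced subgraph~\cite{baryossef}, is the same for $G$ and $\GT$. So are the clique cover number, its fractional version, and the min-rank. So is the best vector linear rate over any field, because transposing a matrix preserves its rank. Linear network codes can be reversed in the same way~\cite{koetter,riis}. It is therefore natural to ask whether
\begin{equation}
\label{eq:question}
R_{opt}(G)=R_{opt}(\GT)\quad\text{for every }G.
\end{equation}

Riis~\cite{riis} and Dougherty and Zeger~\cite{dougherty} found multiple-unicast networks whose exact solvability is lost under reversal. Such examples do not separate the capacities, since the reversed network may still be solvable with a vanishing loss of rate. Baber \emph{et al.}~\cite{baber} ask whether the asymptotic guessing number of a graph can change under reversal, which is equivalent to asking whether (\ref{eq:question}) fails~\cite{threestories}. They show that the bounds given by information inequalities can differ in the two directions, but leave the question itself open. A related result of Kaced~\cite{kaced} is that the almost entropic cone is not closed under polymatroid duality. To our knowledge, no counterexample to (\ref{eq:question}) was known.

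Our main result (Theorem~\ref{thm:reverse}) is that (\ref{eq:question}) fails by a polynomial factor. We construct graphs with
$$
R_{opt}(G)\le N^{1/8+o(1)}\qquad\text{and}\qquad R_{opt}(\GT)\ge \tfrac12 N^{1/4}.
$$
Reversal can thus essentially square the rate. The result does not depend on the formulation of the problem: the code for $G$ has block length one and makes no errors, while the converse for $\GT$ allows any block length and requires only a vanishing bit-error probability. It follows that guessing numbers are not reversible, and that reversing a multiple-unicast network can reduce its capacity by a factor polynomial in the number of sessions.

Our second result determines how much linear codes can lose. Lubetzky and Stav~\cite{lubetzky} showed that \emph{scalar} linear codes can lose a factor $N^{1-o(1)}$ if the field is fixed in advance, and a factor $N^{1/2-o(1)}$ if it may be chosen to suit the instance. For \emph{vector} linear codes over a freely chosen field, Blasiak, Kleinberg, and Lubetzky~\cite{bkl_lex} obtained a gap of $N^{\delta}$ for a small constant $\delta>0$ (see also Lovett~\cite{lovett} for general networks). Theorem~\ref{thm:linear} gives a gap of $N^{1-o(1)}$. It holds for undirected graphs, and against all block lengths, all fields, rings, and abelian groups, and any time sharing among them. No gap can exceed $N$.

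The proofs draw on several earlier ideas. The converse uses the same submodular function as the linear programming bound of~\cite{bkl_lp}. We show that this function must be strictly submodular in many places and add up the deficits, as Csirmaz~\cite{csirmaz} does for secret sharing. The achievable scheme extends the concatenation used for lexicographic products in~\cite{bkl_lex}, and is related to composite coding~\cite{composite}. The building blocks are the graphs defined by Hamming distance modulo a prime power. These go back to Frankl and Wilson~\cite{frankl}, and were used in two characteristics by Alon~\cite{alon}, by Grolmusz~\cite{grolmusz}, and, for index coding, by Lubetzky and Stav~\cite{lubetzky}. The lower bound for linear codes adapts the rank argument of Haemers~\cite{haemers} as it is used in~\cite{lubetzky}. The main new ingredients are the array bound of Theorem~\ref{thm:array} and an instance to which it applies in one direction only.

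The remainder of the paper is arranged as follows. Section~\ref{sec:defn} defines the problem. Sections~\ref{sec:lower} and~\ref{sec:scheme} give the lower bound and the achievable scheme. Section~\ref{sec:reverse} combines them to prove irreversibility, and Section~\ref{sec:linear} treats linear codes. Two lemmas on polynomials are proved in the Appendix.

\section{Problem Definition}
\label{sec:defn}

Logarithms are to base $2$, $[m]=\{1,\ldots,m\}$, and $H_b(\cdot)$ is the binary entropy function.

An \emph{instance} is a loopless directed graph $G$ on a set $V$ of size $N$. For each $v\in V$ there is a source $S_v$, which emits i.i.d.\ uniform bits independently of the other sources. Decoder $v$ demands $S_v$ and has $S_w$ for all $w$ in its out-neighborhood $Y(v)$. We then say that $v$ \emph{has} $w$. We write
$$
A(v)=V\setminus\big(Y(v)\cup\{v\}\big)
$$
for the set of sources that Decoder $v$ neither has nor demands. For $U\subseteq V$, $S_U^n$ denotes the first $n$ bits of each source in $U$.

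\begin{definition}
An $(n,M,D)$ \emph{code} consists of an encoder, which maps $S_V^n$ to a message $J\in[M]$, and for each $v\in V$ a decoder, which maps $(J,S^n_{Y(v)})$ to an estimate $\hat S_v^n\in\{0,1\}^n$, such that
$$
\frac1n\sum_{k=1}^n \Pr\big(\hat S_{v,k}\neq S_{v,k}\big)\le D\quad\text{for all } v\in V.
$$
\end{definition}

\begin{definition}
The \emph{optimal rate} $R_{opt}(G)$ is the infimum of the numbers $R$ such that, for every $D>0$, there is an $(n,M,D)$ code with $n^{-1}\log M\le R$. The \emph{scalar rate} $R_1(G)$ is the least integer $k$ for which there is a $(1,2^k,0)$ code.
\end{definition}

Clearly $R_{opt}(G)\le R_1(G)$. The optimal rates under vanishing block error and under zero error lie between these two quantities. We prove converses for $R_{opt}$ and achievability for $R_1$, so the results hold in all of these formulations.

\begin{definition}
The \emph{reverse} of $G$ is the instance $\GT$ on $V$ in which $v$ has $w$ if and only if $w$ has $v$ in $G$. An instance is \emph{undirected} if $G=\GT$.
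\end{definition}

\section{Lower Bound for Index Coding}
\label{sec:lower}

The DSM+ bound~\cite{unal} collects one bit from each decoder in a suitably ordered sequence. Our bound collects up to one bit from each entry of a two-dimensional array.

\begin{definition}
\label{def:array}
An $m\times m$ \emph{array} in $G$ assigns to each pair $(i,j)\in[m]^2$ two sets $P_{ij},Q_{ij}\subseteq V$ and a decoder $v_{ij}\in P_{ij}$ such that $A(v_{ij})$ contains
\\
1) the set $P_{ij}\setminus\{v_{ij}\}$,
\\
2) the set $P_{i'j'}$ for all $i'<i$ and all $j'$, and
\\
3) the set $Q_{i'j'}$ for all $j'<j$ and all $i'$.
\end{definition}

\begin{theorem}[Array Lower Bound]
\label{thm:array}
Let $V$ be partitioned into sets of size $L$, called clusters. Suppose that there is a random $m\times m$ array in $G$ such that, for every $(i,j)$, the set $P_{ij}\cup Q_{ij}$ is a cluster and, given this cluster, $v_{ij}$ is uniformly distributed on it. Then
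$$
R_{opt}(G)\ge \frac{m^2L}{m^2+L}.
$$
\end{theorem}

The idea is that if the rate is much less than $L$, then the effect of a typical source on the message is masked by the other sources in its cluster. Condition 1) prevents the rest of $P_{ij}$ from masking $v_{ij}$. Hence the effects of $P_{ij}$ and $Q_{ij}$ must overlap. Conditions 2) and 3) make the $m^2$ overlaps add.

\begin{proof}[Proof of Theorem~\ref{thm:array}]
Fix an $(n,M,D)$ code with $D\le 1/2$ and message $J$. For $U,X,Z\subseteq V$, define
$$
h(U)=\frac1n H\big(J\,\big|\,S^n_{V\setminus U}\big),\qquad h(X|Z)=h(X\cup Z)-h(Z).
$$
Then $h(\emptyset)=0$ and $h(V)\le n^{-1}\log M$. We write $h(v|Z)$ for $h(\{v\}|Z)$.

\begin{lemma}
\label{lem:h}
The function $h$ is nondecreasing and submodular, and $h(v|U)\ge 1-H_b(D)$ whenever $U\subseteq A(v)$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:h}]
Let $v\notin U$ and $W=V\setminus(U\cup\{v\})$. Since the sources are independent,
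$$
n\,h(v|U)=I(J;S_v^n|S_W^n)=n-H(S_v^n|J,S_W^n).
$$
This is nonnegative, and it does not increase when $U$ grows, because $W$ then shrinks. This proves the first two claims. If $U\subseteq A(v)$, then $W\supseteq Y(v)$, so $\hat S_v^n$ is a function of $(J,S_W^n)$. Fano's inequality and the concavity of $H_b$ then give $H(S_v^n|J,S_W^n)\le nH_b(D)$.
\end{proof}

Next, for $X,X',Z\subseteq V$, define
$$
\Delta(X;X'|Z)=h(X|Z)-h(X|X'\cup Z).
$$
This quantity is symmetric in $X$ and $X'$, and it is nonnegative by Lemma~\ref{lem:h}. Expanding the definitions gives the chain rule
$$
\Delta(X_1\cup X_2;X'|Z)=\Delta(X_1;X'|Z)+\Delta(X_2;X'|Z\cup X_1).
$$
In particular, $\Delta$ is nondecreasing in each of its first two arguments.

Fix a realization of the array and let
$$
P_i=\bigcup_{j}P_{ij},\qquad Q_j=\bigcup_iQ_{ij},\qquad Z_{ij}=\bigcup_{i'<i}P_{i'}\ \cup\ \bigcup_{j'<j}Q_{j'}.
$$
Also let $Z'_{ij}=Z_{ij}\cup(P_{ij}\setminus\{v_{ij}\})$ and $B_{ij}=P_{ij}\cup Q_{ij}$. Definition~\ref{def:array} says that $Z'_{ij}\subseteq A(v_{ij})$. We can write
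\begin{align}
h(V)&\ge \Delta\Big(\bigcup_iP_i\,;\,\bigcup_jQ_j\,\Big|\,\emptyset\Big)\notag\\
&\overset{a}{=}\sum_{i,j}\Delta(P_i;Q_j|Z_{ij})\notag\\
&\overset{b}{\ge}\sum_{i,j}\Delta(P_{ij};Q_{ij}|Z_{ij})\notag\\
&\overset{c}{\ge}\sum_{i,j}\big[h(v_{ij}|Z'_{ij})-h(v_{ij}|Z'_{ij}\cup Q_{ij})\big]\notag\\
&\overset{d}{\ge}\sum_{i,j}\big[1-H_b(D)-h\big(v_{ij}\,\big|\,B_{ij}\setminus\{v_{ij}\}\big)\big],\label{eq:chain}
\end{align}
where
\\
$a$: is the chain rule, applied first over $i$ and then over $j$;
\\
$b$: holds because $P_{ij}\subseteq P_i$ and $Q_{ij}\subseteq Q_j$;
\\
$c$: is the chain rule with $X_1=P_{ij}\setminus\{v_{ij}\}$ and $X_2=\{v_{ij}\}$, with the first term dropped;
\\
$d$: follows from Lemma~\ref{lem:h}, since $Z'_{ij}\subseteq A(v_{ij})$ and $Z'_{ij}\cup Q_{ij}\supseteq B_{ij}\setminus\{v_{ij}\}$.

For any cluster $B=\{w_1,\ldots,w_L\}$, submodularity gives
$$
\sum_{k=1}^L h\big(w_k\,\big|\,B\setminus\{w_k\}\big)\le\sum_{k=1}^L h\big(w_k\,\big|\,\{w_1,\ldots,w_{k-1}\}\big)=h(B)\le h(V).
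$$
Since $v_{ij}$ is uniform on $B_{ij}$ given $B_{ij}$, the expectation of $h(v_{ij}|B_{ij}\setminus\{v_{ij}\})$ is at most $h(V)/L$. Averaging (\ref{eq:chain}) over the array therefore yields
$$
h(V)\ge m^2\Big(1-H_b(D)-\frac{h(V)}{L}\Big),
$$
and so
\begin{equation}
\label{eq:withD}
\frac{\log M}{n}\ge h(V)\ge\big(1-H_b(D)\big)\frac{m^2L}{m^2+L}.
\end{equation}
Letting $D\to0$ completes the proof.
\end{proof}

\begin{remark}
Inequality (\ref{eq:withD}) bounds the entire rate-distortion function. The separation in Section~\ref{sec:reverse} therefore persists, up to a constant factor, even if the decoders of the reversed instance are allowed any fixed Hamming distortion $D<1/2$.
\end{remark}

\section{Achievable Scheme for Index Coding}
\label{sec:scheme}

Our scheme first compresses each cluster separately and then treats the compressed clusters as the sources of a second index coding problem.

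\begin{definition}
\label{def:layered}
Let $\Gamma$ be an instance on a set $\Omega$ of \emph{labels}, and let $\mathcal B$ be a finite set. For each $(b,a)\in\mathcal B\times\Omega$, let $K(b,a)$ be a subset of $\mathcal B\setminus\{b\}$. The \emph{layered instance} determined by $\Gamma$ and $K$ has vertex set $\mathcal B\times\Omega$, and Decoder $(b,a)$ has
\\
1) the source $(b,a')$ whenever $a$ has $a'$ in $\Gamma$, and
\\
2) every source $(b',a')$ with $b'\in K(b,a)$.
\\
We call $\{b\}\times\Omega$ \emph{cluster} $b$.
\end{definition}

\begin{proposition}
\label{prop:layered}
Let $G$ be the layered instance determined by $\Gamma$ and $K$. Suppose that there is a map $E:\{0,1\}^{\mathcal B}\to\{0,1\}^k$ such that, for every $(b,a)$, the bit $z_b$ is a function of $E(z)$ and $(z_{b'})_{b'\in K(b,a)}$. Then
$$
R_1(G)\le k\,R_1(\Gamma).
$$
\end{proposition}

\begin{proof}
Let $\rho=R_1(\Gamma)$. The encoder applies an optimal scalar code for $\Gamma$ to each cluster $b$, obtaining bits $z_b^{(1)},\ldots,z_b^{(\rho)}$. It sends $E(z^{(1)}),\ldots,E(z^{(\rho)})$. Decoder $(b,a)$ has all of cluster $b'$ for each $b'\in K(b,a)$, so it can compute the bits $z_{b'}^{(l)}$ of these clusters. It can therefore recover $z_b^{(1)},\ldots,z_b^{(\rho)}$. It then acts as Decoder $a$ of $\Gamma$.
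\end{proof}

\begin{remark}
When $K(b,a)$ does not depend on $a$, the layered instance is a lexicographic product and the scheme is the one in~\cite{bkl_lex}. The reverse is then again a lexicographic product. When $K(b,a)$ depends on $a$, a decoder of the reversed instance may have only part of another cluster, and it then cannot compute the compressed form of that cluster. This is the asymmetry that we shall exploit.
\end{remark}

We use the following instances in the role of $\Gamma$. Let $d(\cdot,\cdot)$ denote Hamming distance.

\begin{definition}
For a positive integer $\ell$ and a prime power $q$, let $\Gamma_q$ be the undirected instance on $\Omega=\{0,1\}^\ell$ in which $a$ has $a'$ if and only if $a\ne a'$ and $q$ divides $d(a,a')$.
\end{definition}

The next lemma is well known (cf.~\cite{frankl,barrington}). We prove it in the Appendix for completeness.

\begin{lemma}
\label{lem:poly}
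Let $q$ be a power of the prime $p$, and fix $a\in\Omega$. As a function of $a'\in\Omega$ with values in $\F_p$, the indicator $\one\{q\text{ divides }d(a,a')\}$ is a multilinear polynomial of degree less than $q$.
\end{lemma}

We shall repeatedly use the fact that there are at most $(\ell+1)^r$ multilinear monomials of degree at most $r$ in $\ell$ variables.

\begin{corollary}
\label{cor:inner}
If $q$ is a power of the prime $p$, then $R_1(\Gamma_q)\le\lceil\log p\rceil\,(\ell+1)^{q-1}$.
\end{corollary}

\begin{proof}
The encoder sends $\sum_{a'}\phi(a')S_{a'}\bmod p$ for every multilinear monomial $\phi$ of degree less than $q$. By Lemma~\ref{lem:poly}, Decoder $a$ can compute the sum modulo $p$ of the $S_{a'}$ for which $q$ divides $d(a,a')$. One term of this sum is $S_a$, and the decoder has all of the others.
\end{proof}

\section{Irreversibility Results for Index Coding}
\label{sec:reverse}

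We now construct an instance to which Proposition~\ref{prop:layered} applies and whose reverse is subject to Theorem~\ref{thm:array}.

Let $\ell$ be a positive even integer, and set $L=2^\ell$ and $m=2^{\ell/2}$. Let $q_2$ be the least power of $2$ exceeding $\sqrt\ell$, and let $q_3$ be the least power of $3$ exceeding $\sqrt\ell$. Then
\begin{equation}
\label{eq:q}
q_2\le2\sqrt\ell,\qquad q_3\le3\sqrt\ell,\qquad q_2q_3>\ell.
\end{equation}
By choosing a basis over $\F_2$, identify $\Omega=\{0,1\}^\ell$ with the field of $L$ elements. Fix distinct elements $\alpha_1,\ldots,\alpha_m$ of this field. Define $g:\Omega\to\F_2$ by
$$
g(a)=\one\{q_2\text{ divides }d(0,a)\}.
$$

The clusters are indexed by $\mathcal B=[m]\times\Omega\times[m]\times\Omega$. One can think of $b=(i,x,j,y)$ as the pair of points $(\alpha_i,x)$ and $(\alpha_j,y)$ in the plane over $\Omega$. For $b=(i,x,j,y)$, $b'=(i',x',j',y')$, and a label $a$, define the element of $\F_2$
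\begin{equation}
\label{eq:mu}
\mu_a(b,b')=1+\one\{i\ne i'\}\;g\Big(a+\frac{x+x'}{\alpha_i+\alpha_{i'}}\Big)+\one\{j\ne j'\}\Big[1+g\Big(a+\frac{y+y'}{\alpha_j+\alpha_{j'}}\Big)\Big].
\end{equation}
A term whose indicator is zero is omitted, so there is no division by zero. The two fractions are the slopes of the lines joining corresponding points of $b$ and $b'$. Note that $\mu_a(b,b)=1$ and $\mu_a(b,b')=\mu_a(b',b)$.

Let $G_\ell$ be the layered instance determined by $\Gamma_{q_3}$ and
$$
K(b,a)=\{b'\ne b:\ \mu_a(b,b')=1\}.
$$
It has $N=m^2L^3=2^{4\ell}$ decoders. Inside a cluster, $G_\ell$ and its reverse agree. For $b\neq b'$,
\begin{align}
(b,a)\text{ has }(b',a')\text{ in }G_\ell&\iff\mu_{a}(b,b')=1,\notag\\
(b,a)\text{ has }(b',a')\text{ in }\GT_\ell&\iff\mu_{a'}(b,b')=1.\label{eq:reversed}
\end{align}
Thus the two instances differ only in whether the label of the decoder or the label of the source is used.

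\begin{theorem}
\label{thm:reverse}
For every positive even $\ell$, the instance $G_\ell$ with $N=2^{4\ell}$ decoders satisfies
$$
R_{opt}(G_\ell)\le R_1(G_\ell)\le 4(\ell+1)^{5\sqrt\ell}\,N^{1/8}=N^{1/8+o(1)}
$$
and
$$
R_{opt}(\GT_\ell)\ge\tfrac12N^{1/4}.
$$
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:reverse}]
\textit{1. Achievability:}
Let $\Psi$ be the collection of functions from $\mathcal B$ to $\F_2$ of either of the forms
$$
(i',x',j',y')\mapsto\one\{i'=c\}\,\phi(x'),\qquad (i',x',j',y')\mapsto\one\{j'=c\}\,\phi(y'),
$$
where $c\in[m]$ and $\phi$ is a multilinear monomial of degree less than $q_2$ in $\ell$ bits. Then $|\Psi|\le2m(\ell+1)^{q_2-1}$.

We claim that, for each $(b,a)$, the function $\mu_a(b,\cdot)$ lies in the $\F_2$-span of $\Psi$. The first two terms of (\ref{eq:mu}) depend on $b'$ only through $(i',x')$. For fixed $i'\ne i$, the map
$$
x'\mapsto a+\frac{x+x'}{\alpha_i+\alpha_{i'}}
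$$
is affine over $\F_2$. By Lemma~\ref{lem:poly}, $g$ has degree less than $q_2$, and composition with an affine map does not raise the degree. For $i'=i$ the two terms sum to a constant. So for each fixed $i'$, their sum is a polynomial of degree less than $q_2$ in the bits of $x'$. It is therefore a linear combination of functions of the first form. In the same way, the third term is a linear combination of functions of the second form. This proves the claim.

Now define
$$
E(z)=\Big(\sum_{b'\in\mathcal B}\psi(b')\,z_{b'}\bmod 2\Big)_{\psi\in\Psi}.
$$
By the claim, $E(z)$ determines, for every $(b,a)$, the mod-2 sum
$$
\sum_{b'\in\mathcal B}\mu_a(b,b')\,z_{b'}=z_b+\sum_{b'\in K(b,a)}z_{b'}.
$$
Hence Proposition~\ref{prop:layered} applies with $k=|\Psi|$. Using Corollary~\ref{cor:inner} and (\ref{eq:q}), we get
$$
R_1(G_\ell)\le 2m(\ell+1)^{q_2-1}\cdot2(\ell+1)^{q_3-1}\le4m(\ell+1)^{5\sqrt\ell}.
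$$
Since $m=N^{1/8}$ and $\ell=\frac14\log N$, this is the desired upper bound.

\textit{2. Converse:}
We exhibit a random array in $\GT_\ell$. Choose $s$, $x_0$, and $y_0$ independently and uniformly from $\Omega$. They describe two lines of common slope $s$. Let
$$
b_{ij}=(i,\ x_0+\alpha_is,\ j,\ y_0+\alpha_js),\qquad T=\{a\in\Omega:\ g(a+s)=1\},
$$
and
$$
P_{ij}=\{b_{ij}\}\times T,\qquad Q_{ij}=\{b_{ij}\}\times(\Omega\setminus T),\qquad v_{ij}=(b_{ij},s).
$$
Since $g(0)=1$, we have $s\in T$, and so $v_{ij}\in P_{ij}$. We check the conditions of Definition~\ref{def:array}.

For condition 1), let $a\in T\setminus\{s\}$. Then $q_2$ divides $d(s,a)$, and $0<d(s,a)\le\ell<q_2q_3$. As $q_2$ and $q_3$ are coprime, $q_3$ does not divide $d(s,a)$. Hence $v_{ij}$ does not have $(b_{ij},a)$.

For conditions 2) and 3), substitute $b_{ij}$ and $b_{i'j'}$ into (\ref{eq:mu}). Each slope that appears equals $s$, so
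\begin{align*}
\mu_a(b_{ij},b_{i'j'})&=1+\one\{i\ne i'\}\,g(a+s)+\one\{j\ne j'\}\big[1+g(a+s)\big]\\
&=\begin{cases}\one\{i=i'\}&\text{if }a\in T,\\ \one\{j=j'\}&\text{if }a\notin T.\end{cases}
\end{align*}
The $b_{ij}$ are distinct, so (\ref{eq:reversed}) applies. It shows that, in $\GT_\ell$, Decoder $v_{ij}$ has no source in $P_{i'j'}$ when $i'\ne i$, and no source in $Q_{i'j'}$ when $j'\ne j$. None of these sets contains $v_{ij}$ itself. Conditions 2) and 3) follow.

Finally, $P_{ij}\cup Q_{ij}$ is cluster $b_{ij}$. For fixed $(i,j)$, the triple $(x_0+\alpha_is,\ y_0+\alpha_js,\ s)$ is uniform on $\Omega^3$. Therefore, given $b_{ij}$, the label $s$ of $v_{ij}$ is uniform on $\Omega$. Theorem~\ref{thm:array} now applies, and since $m^2=L=N^{1/4}$,
$$
R_{opt}(\GT_\ell)\ge\frac{m^2L}{m^2+L}=\tfrac12N^{1/4}.
$$
\end{proof}

We record three consequences. Call a function $F$ of instances \emph{reversible} if $F(G)=F(\GT)$ for all $G$.

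\begin{corollary}
Every reversible lower bound on $R_{opt}$, and every reversible upper bound on $R_{opt}$, is off by a factor of at least $N^{1/8-o(1)}$ on infinitely many instances.
\end{corollary}

\begin{proof}
A reversible lower bound satisfies $F(\GT_\ell)=F(G_\ell)\le R_{opt}(G_\ell)$. A reversible upper bound satisfies $F(G_\ell)=F(\GT_\ell)\ge R_{opt}(\GT_\ell)$. Now apply Theorem~\ref{thm:reverse}.
\end{proof}

\begin{corollary}
For all large even $\ell$, the asymptotic guessing numbers of $G_\ell$ and $\GT_\ell$ are different.
\end{corollary}

\begin{proof}
The asymptotic guessing number of a graph on $N$ vertices equals $N$ minus its optimal zero-error index coding rate~\cite{threestories}. That rate lies between $R_{opt}$ and $R_1$, and $R_1(G_\ell)<R_{opt}(\GT_\ell)$ for large $\ell$.
\end{proof}

This answers the question of Baber \emph{et al.}~\cite{baber}. For the last consequence, the \emph{reverse} of a multiple-unicast network is obtained by reversing every link and exchanging the sender and the receiver of every session. The \emph{capacity} of the network is the supremum of the rates that all sessions can achieve simultaneously with vanishing error probability.

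\begin{corollary}
There are acyclic multiple-unicast networks with $N$ sessions and unit-capacity links whose capacity exceeds that of their reverse by a factor of at least $N^{1/8-o(1)}$.
\end{corollary}

\begin{proof}
Given an instance $G$, take a sender and a receiver for each $v\in V$, and one bottleneck link. Join every sender to the tail of the bottleneck, and join its head to every receiver. Also join sender $w$ to receiver $v$ whenever $v$ has $w$. A scalar code for $G$ shows that the capacity is at least $1/R_1(G)$. Conversely, everything that receiver $v$ sees is a function of the bottleneck message and the sources in $Y(v)$, so the capacity is at most $1/R_{opt}(G)$. The reverse of the network built from $G$ is the network built from $\GT$. Taking $G=G_\ell$ gives the result.
\end{proof}

\begin{remark}
We do not know the best exponent in Theorem~\ref{thm:reverse}, nor whether $R_{opt}(\GT)$ is bounded by any function of $R_{opt}(G)$. Also, the two bounds in the theorem separate only when $\ell$ is large, so it does not provide a small irreversible instance.
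\end{remark}

\section{The Largest Gap Between Linear and Nonlinear Codes}
\label{sec:linear}

The code for $G_\ell$ uses one layer in characteristic $3$ and one in characteristic $2$. We next use many layers, each in its own characteristic, so that a linear code can exploit at most one of them at a time. We adopt a broad notion of linearity.

\begin{definition}
A \emph{linear code} for $G$ consists of finite abelian groups $\mathcal X_v$, $v\in V$, of a common order $\chi\ge2$, a finite abelian group $\mathcal J$, and a homomorphism $\Phi:\bigoplus_v\mathcal X_v\to\mathcal J$ such that, for every $v$, the symbol $x_v$ is a function of $\Phi(x)$ and $(x_w)_{w\in Y(v)}$. Its rate is $\log|\mathcal J|/\log\chi$. The infimum of these rates is $R_{lin}(G)$.
\end{definition}

This includes vector linear codes over finite fields and over finite modules, as well as time sharing among such codes, which corresponds to a direct sum. Allowing a small block error probability changes nothing. Indeed, given what Decoder $v$ sees, $x_v$ is uniform on a coset of a fixed subgroup, so the least error probability is either $0$ or at least $1/2$.

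\begin{theorem}
\label{thm:linear}
There is an explicit infinite family of undirected instances $G$ such that
$$
R_{opt}(G)\le R_1(G)\le 2^{O((\log N\log\log N)^{2/3})}\qquad\text{and}\qquad R_{lin}(G)\ge \frac{N}{2^{O((\log N\log\log N)^{2/3})}}.
$$
In particular, $R_{lin}(G)/R_{opt}(G)\ge N^{1-o(1)}$.
\end{theorem}

The proof needs two lemmas. Say that an integer matrix has \emph{width} at most $\kappa$ if it is a product $UW$ of integer matrices in which $U$ has at most $\kappa$ columns.

\begin{lemma}
\label{lem:rank}
Suppose that for every prime $p$ there is an integer matrix $C$, indexed by $V\times V$ and of width at most $\kappa$, such that no diagonal entry is divisible by $p$ and $C_{vw}=0$ whenever $v$ has $w$. Then $R_{lin}(G)\ge N/\kappa$.
\end{lemma}

\begin{proof}
Fix a linear code. Comparing any input $x$ with the zero input shows that
\begin{equation}
\label{eq:kernel}
\Phi(x)=0\ \text{ and }\ x_w=0\text{ for all }w\in Y(v)\quad\Longrightarrow\quad x_v=0.
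\end{equation}
Fix a prime $p$ and the corresponding matrix $C=UW$. Let $\mathcal X_v^{(p)}$ and $\mathcal J^{(p)}$ denote the subgroups of elements whose order is a power of $p$. For each row $l$ of $W$, define the homomorphism
$$
\Phi_l:\bigoplus_v\mathcal X_v^{(p)}\to\mathcal J^{(p)},\qquad\Phi_l(x)=\Phi\big((W_{lw}x_w)_{w\in V}\big).
$$
Suppose that $\Phi_l(x)=0$ for all $l$. Then for every $v$,
$$
\Phi\big((C_{vw}x_w)_{w\in V}\big)=\sum_lU_{vl}\Phi_l(x)=0.
$$
The argument of $\Phi$ here vanishes on $Y(v)$, so (\ref{eq:kernel}) gives $C_{vv}x_v=0$. Since $p$ does not divide $C_{vv}$, we get $x_v=0$. Thus $x\mapsto(\Phi_l(x))_l$ is injective, and
$$
\prod_{v\in V}\big|\mathcal X_v^{(p)}\big|\le\big|\mathcal J^{(p)}\big|^{\kappa}.
$$
Multiplying over all primes $p$ gives $\chi^N\le|\mathcal J|^\kappa$.
\end{proof}

The second lemma, proved in the Appendix, provides a single matrix for $\Gamma_p$ that serves for every prime other than $p$.

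\begin{lemma}
\label{lem:integer}
For every prime $p$ there is an integer matrix $C^{(p)}$, indexed by $\Omega\times\Omega$ and of width at most $(\ell+1)^{\lfloor\ell/p\rfloor}$, whose diagonal entries are powers of $p$ and whose $(a,a')$ entry is zero whenever $a$ has $a'$ in $\Gamma_p$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:linear}]
Let $u$ be a large integer and set $\ell=u^2$. Let $p_1,\ldots,p_t$ be the primes in $(u,2u]$. By the prime number theorem, $t=\Theta(u/\log u)$. Let $G$ be the lexicographic product of $\Gamma_{p_1},\ldots,\Gamma_{p_t}$. That is, $V=\Omega^t$, and for distinct $v,w\in V$, Decoder $v$ has $w$ if and only if $v_k$ has $w_k$ in $\Gamma_{p_k}$, where $k$ is the first coordinate in which $v$ and $w$ differ. This instance is undirected, and $\log N=t\ell=\Theta(u^3/\log u)$. Hence
\begin{equation}
\label{eq:size}
u^2=\Theta\big((\log N\log\log N)^{2/3}\big)\qquad\text{and}\qquad(\ell+1)^{ut}=2^{O(u^2)}.
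\end{equation}

\textit{1. Achievability:}
By Corollary~\ref{cor:inner}, $R_1(\Gamma_{p_k})\le(\ell+1)^{2u}$ for every $k$. Now $G$ is a layered instance in which $\Gamma$ is the product of the last $t-1$ factors and $K(b,a)$ is the side information set of $b$ in $\Gamma_{p_1}$. In Proposition~\ref{prop:layered} we may take $E$ to be an optimal scalar code for $\Gamma_{p_1}$. By induction on the number of factors,
$$
R_1(G)\le\prod_{k=1}^tR_1(\Gamma_{p_k})\le(\ell+1)^{2ut}=2^{O(u^2)}.
$$

\textit{2. Converse:}
Fix a prime $p$. For $k\in[t]$, let $C_k=C^{(p_k)}$ if $p_k\ne p$, and let $C_k$ be the $2^\ell\times2^\ell$ identity matrix if $p_k=p$. The second case occurs for at most one $k$. Let
$$
C=C_1\otimes\cdots\otimes C_t.
$$
No diagonal entry of $C$ is divisible by $p$. If $v$ has $w$, and $k$ is the first coordinate in which they differ, then the $(v_k,w_k)$ entry of $C_k$ is zero in both cases, so $C_{vw}=0$. Taking the Kronecker product of the factorizations, and using $\lfloor\ell/p_k\rfloor\le u$, we see that $C$ has width at most
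$$
\kappa=2^\ell(\ell+1)^{ut}=2^{O(u^2)}.
$$
This bound does not depend on $p$, so Lemma~\ref{lem:rank} gives $R_{lin}(G)\ge N/\kappa$. The theorem now follows from (\ref{eq:size}).
\end{proof}

\begin{remark}
Every instance satisfies $1\le R_{opt}(G)$ and $R_{lin}(G)\le N$, so the exponent in Theorem~\ref{thm:linear} cannot be improved. On these instances, no scheme that can be realized linearly saves more than a factor $N^{o(1)}$ over sending all of the sources uncoded.
\end{remark}

\section*{Appendix}

Both lemmas rest on the following observation. For $a,a'\in\{0,1\}^\ell$,
\begin{equation}
\label{eq:binom}
\binom{d(a,a')}{k}=\sum_{I\subseteq[\ell],\,|I|=k}\ \prod_{l\in I}\big(a_l+a'_l-2a_la'_l\big).
\end{equation}
For fixed $a$, this is a multilinear polynomial in $a'$ of degree at most $k$ with integer coefficients.

\begin{proof}[Proof of Lemma~\ref{lem:poly}]
Every base-$p$ digit of $q-1$ equals $p-1$. By Lucas' theorem, $\binom{c}{q-1}$ is therefore congruent to $1$ modulo $p$ if $c\equiv q-1\pmod q$, and to $0$ otherwise. Hence for every integer $d\ge0$,
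$$
\one\{q\text{ divides }d\}\equiv\binom{d+q-1}{q-1}=\sum_{k=0}^{q-1}\binom{q-1}{k}\binom{d}{k}\pmod p,
$$
where the equality is Vandermonde's identity. Setting $d=d(a,a')$ and using (\ref{eq:binom}) gives the result.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:integer}]
Let $r=\lfloor\ell/p\rfloor$ and write $r!=p^er'$ with $r'$ not divisible by $p$. Consider the polynomial of degree $r$
$$
\theta(d)=\frac1{r'}\prod_{k=1}^r(kp-d).
$$
We first check that $\theta(d)$ is an integer for every integer $d$. Choose an integer $d'$ with $pd'\equiv d\pmod{r'}$. Then
$$
\prod_{k=1}^r(kp-d)\equiv p^r\prod_{k=1}^r(k-d')\equiv0\pmod{r'},
$$
because a product of $r$ consecutive integers is divisible by $r!$. By Newton's forward difference formula, $\theta(d)$ is therefore an integer combination of $\binom d0,\ldots,\binom dr$.

Let the $(a,a')$ entry of $C^{(p)}$ be $\theta(d(a,a'))$. The diagonal entries equal $\theta(0)=p^{r+e}$. If $a$ has $a'$ in $\Gamma_p$, then $d(a,a')=kp$ for some $k\in[r]$, so the entry is zero. By (\ref{eq:binom}), each row of $C^{(p)}$ is an integer combination of the multilinear monomials of degree at most $r$, viewed as functions of $a'$. Thus $C^{(p)}=UW$, where the rows of $W$ are these monomials and $U$ holds the coefficients. The width is at most $(\ell+1)^r$.
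\end{proof}

\end{document}
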